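\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\s}{\mathfrak{s}}

\title{Unwrapped dual knots and the Bleiler--Litherland conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Bleiler and Litherland that a lens space obtained by non-trivial surgery on a hyperbolic knot in $S^3$ has order at least $18$. We also show that a non-trivial surgery on such a knot with finite fundamental group has slope at least $17$ in absolute value. Both bounds are sharp. The proofs lift the dual knot of the surgery to the universal cover and examine the open book which it defines there. The same method reduces the Goda--Teragaito conjecture to a single case.
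\end{abstract}

\section{Introduction}

All $3$-manifolds in this paper are oriented, and $-Y$ is $Y$ with its orientation reversed. Contact structures are positive and cooriented. For a knot $K \subset S^3$ and $r \in \mathbb Q$, we write $K(r)$ for the result of $r$-surgery on $K$. The slope $r$ is {\it finite} if $\pi_1(K(r))$ is finite, in which case $K(r)$ is a spherical space form by geometrisation. The {\it order} of a lens space is the order of its fundamental group. Replacing $K$ by its mirror image if necessary, we may always assume that $r>0$.

The finite slopes of torus knots and satellite knots are known \cite{Mo, BL, Wa, Wu1, BH}. Those of hyperbolic knots are not. A lens space slope of a hyperbolic knot is an integer \cite{CGLS}, and a finite slope is an integer or a half-integer \cite{BZ}. The basic example is the $(-2,3,7)$ pretzel knot, for which $18$ and $19$ are lens space slopes and $17$ is a finite slope \cite{FS, BH}. In 1989 Bleiler and Litherland proposed that its lens spaces are as small as possible.

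\begin{conjecture} \label{conj:BL} {\rm (Bleiler--Litherland \cite{BL})}
No non-trivial surgery on a hyperbolic knot in $S^3$ is a lens space of order less than $18$.
\end{conjecture}

Kronheimer, Mrowka, Ozsv\'ath and Szab\'o \cite{KMOS} excluded orders less than $5$. Baker \cite{Ba} showed that a counterexample must have genus $4$ and give a lens space of order $14$, and the same reduction follows from Greene's work \cite{Gr1, Gr2}. The difficulty with this last case is that it does occur for the torus knot $T(3,5)$. A hyperbolic counterexample would have the same surgery and the same knot Floer homology as $T(3,5)$, so the numerical constraints which settle the other cases do not exclude it.

Our first result proves the conjecture.

\begin{theorem} \label{th:lens}
If $K \subset S^3$ is hyperbolic and $K(r)$ is a lens space for some $r \in \mathbb Q$, then its order is at least $18$.
\end{theorem}

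A lens space obtained from a satellite knot has order at least $23$ \cite{BL, Wa, Wu1}. Hence:

\begin{corollary}
A non-trivial knot with a non-trivial lens space surgery of order at most $17$ is a torus knot. \qed
\end{corollary}

Correction terms in Heegaard Floer homology have also been used to restrict non-cyclic finite slopes, by Doig \cite{Do}, Gu \cite{Gu}, Li and Ni \cite{LN}, and Ni and Zhang \cite{NZ}. These methods meet the same difficulty, for instance at the finite slope $13$ of $T(3,5)$. Our second result gives the sharp bound for all finite slopes.

\begin{theorem} \label{th:finite}
If $r$ is a finite slope of a hyperbolic knot in $S^3$, then $|r| \geq 17$.
\end{theorem}

The starting point is the construction of commensurable knots used by Boileau, Boyer, Cebanu and Walsh \cite{BBCW}, which builds on \cite{GAW}. They regard a knot complement as the complement of a fibred knot in a quotient of $S^3$, and obtain other knots in $S^3$ by {\it unwrapping}, that is, by lifting the core of another spherical filling to the universal cover. We apply this to the {\it dual knot} $K^*$, the core of the surgery solid torus in $K(p)$. The fibration of $K$ makes $K^*$ the binding of a rational open book, which supports a contact structure $\xi_{K,p}$ on $-K(p)$. Unwrapping $K^*$ produces an open book on $S^3$. When that open book supports the tight contact structure, its monodromy must twist to the right, and this is a strong restriction on the monodromy of $K$.

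\begin{theorem} \label{th:unwrap}
Let $K$ be a hyperbolic knot of genus $g$ and let $p \geq 2g$ be an integral finite slope. Then $\xi_{K,p}$ is tight. If it is universally tight, then the pseudo-Anosov monodromy of $K$ has exactly $p+1$ prongs at the boundary of the fibre.
\end{theorem}

The number of prongs is at most $4g-2$. On the small spherical manifolds which concern us every tight contact structure is universally tight, and the conflict between these two facts proves Theorems \ref{th:lens} and \ref{th:finite}.

Goda and Teragaito \cite{GT} conjectured that a lens space slope $p$ of a hyperbolic knot of genus $g$ satisfies $2g+8 \leq p \leq 4g-1$. The upper bound is known, and Greene's genus bound \cite{Gr2} gives the lower bound when $p \geq 20$. We obtain the conjecture with one possible exception, which we have not been able to exclude.

\begin{theorem} \label{th:GT}
Let $p > 0$ be a lens space slope of a hyperbolic knot of genus $g$. Then $2g+8 \leq p \leq 4g-1$, unless $(p,g) = (19,6)$. In the latter case the monodromy has $20$ prongs at the boundary, and its only interior singularities are two $3$-pronged points, which it interchanges.
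\end{theorem}

Sections \ref{slopes} and \ref{plumbings} collect what we need about monodromies and about spherical manifolds. Theorem \ref{th:unwrap} is proved in \S \ref{unwrapped}, Theorem \ref{th:lens} in \S \ref{lens}, Theorem \ref{th:finite} in \S \ref{finite}, and Theorem \ref{th:GT} in \S \ref{GT}.

\section{Slopes, prongs and twisting} \label{slopes}

Consider an open book with pseudo-Anosov monodromy, and let $T$ be the boundary of a tubular neighbourhood of a binding component. Under the suspension flow, the boundary prongs of the stable foliation sweep out parallel closed curves on $T$. Orient them by the flow. Their total class $D \in H_1(T)$ is the {\it degeneracy locus}. If $m$ is the meridian, oriented so that it crosses the pages positively, and $\ell$ is the oriented boundary of a page, then
$$D \hbox{ is a positive multiple of } m + c\,\ell,$$
where $c$ is the {\it fractional Dehn twist coefficient} at this component. Signs are such that the right-handed trefoil has $c = 1/6$. If we reverse the ambient orientation and keep the coorientation of the pages, then $\ell$ and $c$ change sign.

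\begin{theorem} \label{th:HKM} {\rm (Honda--Kazez--Mati\'c \cite[Theorem 1.1 and Proposition 3.1]{HKM})}
If an open book with pseudo-Anosov monodromy supports a tight contact structure, then $c > 0$ at every binding component.
\end{theorem}

From now on $K$ is a hyperbolic knot of genus $g$ with a finite slope $r > 0$. Its exterior is $X$, and $\mu, \lambda$ are the standard meridian and longitude. Spherical manifolds are L-spaces \cite{OS2}, so $K$ is an L-space knot. We use the following known properties of such knots.

\begin{itemize}
\item[(L1)] $K$ is fibred \cite{Gh1, Ni1}, its open book supports the tight contact structure on $S^3$ \cite{He}, and $r \geq 2g-1$ \cite{OS3}.

\item[(L2)] The non-zero coefficients of the symmetrised Alexander polynomial $\Delta_K$ are $\pm 1$ and alternate in sign \cite{OS2}. The first two terms are $t^g - t^{g-1}$ \cite{HW}. In particular $g \geq 2$, since the only hyperbolic fibred knot of genus one is the figure-eight.

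\item[(L3)] Suppose that $r = p$ is an integer. Under the usual affine identification of $\hbox{Spin}^c(K(p))$ with $\zz/p$, the correction terms are
$$d(K(p), i) = \frac{(p-2i)^2 - p}{4p} - 2t_i \qquad (0 \leq i \leq p/2),$$
where the $t_i$ are the torsion coefficients of $\Delta_K$ \cite{OS3}. By (L2), $t_{g-1} = t_{g-2} = 1$.

\item[(L4)] If $r = p \geq 2g$ is an integer, then $\HFK(K(p), K^*)$ has rank $p$ \cite[\S 4]{Ras}, \cite{RR}.
\end{itemize}

Let $F$ be the fibre of $K$, let $\varphi$ be the pseudo-Anosov representative of the monodromy, and let $n$ be the number of prongs of $\varphi$ at $\partial F$. If the interior singularities have $k_1, k_2, \ldots \geq 3$ prongs, the Euler--Poincar\'e formula reads
\begin{equation} \label{eq:EP}
n = 4g - 2 - \sum_j (k_j - 2).
\end{equation}
The next lemma is a standard consequence of Gabai's work (cf. \cite{Ga}).

\begin{lemma} \label{lem:degeneracy}
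The degeneracy locus of $K$ is $n\mu + \lambda$. If $r = a/b$ in lowest terms, then $|a - nb| \leq 1$. In particular $r \leq n + 1 \leq 4g-1$.
\end{lemma}

\begin{proof}
The degeneracy locus meets $\partial F$ in $n$ points, so $D = n\mu + j\lambda$ for some integer $j$. By (L1) and Theorem \ref{th:HKM}, $j > 0$. If a slope has intersection number at least $2$ with $D$, the suspended stable lamination remains essential in the corresponding filling, which therefore has infinite fundamental group \cite{GO}. Applying this to $\mu$ gives $j = 1$, and applying it to $r$ gives $|a - nb| \leq 1$.
\end{proof}

The comparison of the stretch factor with the Alexander polynomial in the next proof goes back to Thurston \cite{Th}. See \cite{BHS, Ni3} for related arguments about fibred knots.

\begin{lemma} \label{lem:orientable}
If $g \leq 4$, then $n \leq 4g-3$, and hence $r \leq 4g-2$.
\end{lemma}

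\begin{proof}
Suppose that $n = 4g-2$. By (\ref{eq:EP}) the stable foliation has no interior singularities, so the obstruction to orienting it is a $\varphi$-invariant class $w \in H^1(F; \zz/2)$. As $\Delta_K(1) = 1$, the map $\varphi^* - 1$ is invertible on $H^1(F; \zz/2)$. Thus $w = 0$. The transverse measure then defines an eigenvector of $\varphi^*$ in $H^1(F; \mathbb R)$, so the stretch factor or its negative is a root of $\Delta_K$ \cite{Th}. We show that $\Delta_K$ has no real root of absolute value greater than $1$.

Let $s > 1$. By (L2), $\Delta_K(s)$ is an alternating sum of decreasing positive numbers, so it is positive. Next set $u_0 = 1$ and $u_j = s^j + s^{-j}$ for $j \geq 1$. This is an increasing sequence. The coefficient of $t^{g-2}$ in $\Delta_K$ is $0$ or $1$, so
$$(-1)^g \Delta_K(-s) \geq u_g + u_{g-1} - \sum_{0 \leq j \leq g-3} u_j .$$
For $g \leq 4$ the last sum has at most two terms, and the right-hand side is positive.
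\end{proof}

We need one more fact, though not for Theorem \ref{th:lens}.

\begin{theorem} \label{th:fixed} {\rm (Ni \cite{Ni2}; see also Ghiggini--Spano \cite{GS})}
The pseudo-Anosov monodromy of a hyperbolic L-space knot has no fixed point in the interior of the fibre.
\end{theorem}

\section{Spherical manifolds and plumbings} \label{plumbings}

Let $Y \neq S^3$ be a spherical space form. With one of its orientations, $Y$ is the link of a quotient singularity $\mathbb C^2/G$, and so bounds the minimal resolution $P$ \cite{Br}. This is a negative definite plumbing of spheres along a tree. The sphere at a vertex $v$ has self-intersection $-a_v \leq -2$, and we call $a_v$ the {\it weight} of $v$. We refer to $P$ as a {\it spherical plumbing}. There are two possibilities.

\begin{itemize}
\item $Y$ is a lens space and the tree is a chain. The weights are the entries of a negative continued fraction $p/q = [a_1, \ldots, a_k]$. The opposite orientation bounds the chain associated to $p/(p-q)$.

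\item The tree has a central vertex and three legs. Read from the centre, the legs expand fractions $\alpha_i/q_i$, where $(\alpha_1, \alpha_2, \alpha_3)$ is $(2,2,\alpha)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. If the central weight is $b$, then
\begin{equation} \label{eq:order}
|H_1(Y)| = \alpha_1 \alpha_2 \alpha_3 \Big( b - \sum_i q_i/\alpha_i \Big).
\end{equation}
\end{itemize}

Let $k$ be the number of vertices and let $Q$ be the negative of the intersection form, a positive definite form on $\zz^k$ of determinant $|H_1(Y)|$. In every case the tree is a Dynkin diagram of type $A$, $D$ or $E$. If $Q_0$ is the form of the corresponding root lattice, then
\begin{equation} \label{eq:roots}
Q(y,y) = Q_0(y,y) + \sum_v (a_v - 2) y_v^2 .
\end{equation}
Thus $Q$ has no vector of norm $1$, and its vectors of norm $2$ are supported on the vertices of weight $2$.

We identify $H^2(\partial P)$ with the cokernel of $Q$ and write $v^*$ for the basis covector dual to $v$. By Cramer's rule, $\delta_v := Q^{-1}(v^*, v^*)$ is the determinant of the plumbing with $v$ deleted, divided by $\det Q$. Ozsv\'ath and Szab\'o \cite{OS1} showed that $P$ is {\it sharp}, that is,
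\begin{equation} \label{eq:sharp}
d(\partial P, \s) = \max_x \frac{k - Q^{-1}(x,x)}{4},
\end{equation}
where $x$ runs over the characteristic covectors which represent $\s$.

The tight contact structures on $\partial P$ have been classified. Up to isotopy there are exactly $\prod_v (a_v - 1)$ of them, and they are obtained by Legendrian surgery on the plumbing diagram. This is due to Giroux and Honda \cite{Gi, Ho} for lens spaces, to Wu \cite{Wu2} when $b \geq 3$, and to Ghiggini \cite{Gh2} when $b = 2$. (Ghiggini's theorem requires $\partial P$ to be an L-space, as it is here.)

\begin{lemma} \label{lem:universal}
Suppose that every vertex of a spherical plumbing $P$ has weight $2$, except for one vertex $v$. \\
$(1)$ If $a_v = 3$ and $2\delta_v \notin \zz$, then every tight contact structure on $\partial P$ is universally tight. \\
$(2)$ If $a_v = 4$ and $4\delta_v \notin \zz$, then every tight contact structure on $\partial P$ with non-zero Euler class is universally tight.
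\end{lemma}

\begin{proof}
The complex tangencies to the link of the singularity form a contact structure $\xi_0$ which is covered by the standard structure on $S^3$. Hence $\xi_0$ is universally tight, and so is the structure $\bar \xi_0$ obtained by reversing its coorientation. By adjunction on $P$, their Euler classes are $\mp (a_v - 2)v^*$. The hypothesis on $\delta_v$ implies that $2(a_v-2)v^* \neq 0$ in the cokernel of $Q$, so these two classes are distinct and non-zero.

In case (1) there are only two tight structures, so they are $\xi_0$ and $\bar\xi_0$. In case (2) there is one more. It comes from the Legendrian surgery diagram in which all rotation numbers vanish, and its Euler class is zero.
\end{proof}

\section{Unwrapped dual knots} \label{unwrapped}

Let $p \geq 2g$ be an integral finite slope of $K$ and set $Y = -K(p)$. The fibration of $X$ is a rational open book on $Y$ with binding $K^*$. By \cite{BEV} it supports a contact structure $\xi = \xi_{K,p}$, which has a Reeb field tangent to $K^*$ and positively transverse to the pages.

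\begin{proof}[Proof of Theorem \ref{th:unwrap}]
Tightness follows from work of Hedden and Plamenevskaya \cite[Theorem 1]{HP}. They show that the bottom step of the filtration which $K^*$ induces on $\widehat{CF}(-Y)$ has homology of rank one, and that its generator maps to the contact invariant $c(\xi) \in \HF(-Y)$. By (L4), $\HFK(-Y, K^*)$ and $\HF(-Y)$ both have rank $p$. The spectral sequence of the filtration therefore collapses, so the homology of each step injects into $\HF(-Y)$. Thus $c(\xi) \neq 0$, and $\xi$ is tight \cite{OS4}.

Now let $S^3 \to Y$ be the universal cover, oriented by $Y$. Let $L$ be the inverse image of $K^*$ and let $\widetilde X$ be its exterior. We claim that the fibration of $X$ lifts to an open book with binding $L$.

The meridian of $K^*$ is $\mu^* = p\mu + \lambda$, and $\mu$ is a longitude of $K^*$. The composition $\widetilde X \to X \to S^1$ is a fibration which has degree $p$ on each meridian of $L$. Since these meridians generate $H_1(\widetilde X)$, it lifts through the $p$-fold cover of $S^1$ to a fibration with connected fibres which has degree $1$ on each meridian. This proves the claim. The suspension flow of $\varphi$ lifts to $\widetilde X$, so the monodromy of this open book is pseudo-Anosov and its degeneracy curves cover those of $K$.

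Next we compute its fractional Dehn twist coefficients. Let $e$ be the order of $K^*$ in $\pi_1(Y)$. As $K^*$ generates $H_1(Y) \cong \zz/p$, $e$ is a multiple of $p$. Each component of $\partial \widetilde X$ is the cover of $\partial X$ associated to the lattice spanned by $\mu^*$ and $e\mu$. The least positive multiple of $\lambda$ in this lattice is
$$\ell = \frac{e}{p}\, \lambda = \frac{e}{p}\, \mu^* - e\mu .$$
For the orientation lifted from $K(p)$, the class $\ell$ is the oriented boundary of a page on this component. For the orientation lifted from $Y$, that boundary is $-\ell$. By Lemma \ref{lem:degeneracy}, the degeneracy locus is a positive multiple of
$$\frac{p}{n}\,(n\mu + \lambda) = \mu^* + \Big( \frac{p}{n} - 1 \Big) \lambda = \mu^* + \frac{p}{e} \Big( 1 - \frac{p}{n} \Big) (-\ell).$$
Hence at every component of $L$ we have
\begin{equation} \label{eq:twist}
c = \frac{p}{e} \Big( 1 - \frac{p}{n} \Big).
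\end{equation}

The Reeb field of $\xi$ lifts to one which is tangent to $L$ and positively transverse to the pages, so the open book of $L$ supports the lift of $\xi$. If $\xi$ is universally tight, this lift is tight. Then Theorem \ref{th:HKM} and (\ref{eq:twist}) give $n > p$. Since $|p - n| \leq 1$ by Lemma \ref{lem:degeneracy}, we conclude that $n = p+1$.
\end{proof}

When $K(p)$ is a lens space, $e = p$ and $L$ is a knot whose complement cyclically covers that of $K$, as in \cite{BBCW}.

\begin{corollary} \label{cor:three}
Let $p \geq 2g$ be an integral finite slope of $K$. Suppose that $-K(p)$ bounds a spherical plumbing in which one vertex $v$ has weight $3$, all the others have weight $2$, and $2\delta_v \notin \zz$. Then $n = p+1$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{th:unwrap} with Lemma \ref{lem:universal}(1).
\end{proof}

\section{Proof of Theorem \ref{th:lens}} \label{lens}

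A {\it changemaker} is an integer vector $\sigma = (\sigma_0, \ldots, \sigma_k)$ with $0 \leq \sigma_0 \leq \cdots \leq \sigma_k$ and $\sigma_i \leq 1 + \sigma_0 + \cdots + \sigma_{i-1}$ for each $i$. In view of (\ref{eq:sharp}), the following is a special case of the results of \cite[\S 3]{Gr1}.

\begin{theorem} \label{th:greene} {\rm (Greene)}
Suppose that $p$ is a positive integer and that $K(p)$ bounds a spherical plumbing with $k$ vertices and form $Q$. Then there is a changemaker $\sigma \in \zz^{k+1}$ such that
$$p = \sum \sigma_i^2, \qquad 2g = \sum \sigma_i(\sigma_i - 1),$$
and $(\zz^k, Q)$ is isometric to the orthogonal complement of $\sigma$ in $\zz^{k+1}$.
\end{theorem}

\begin{lemma} \label{lem:list}
Suppose that $K$ is hyperbolic, that $1 \leq p \leq 19$, and that $K(p)$ bounds a spherical plumbing $P$. Then $(p,g)$ is one of
$$(14,4), \quad (18,5), \quad (19,5), \quad (19,6).$$
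In the first case $P$ is the chain $[3,5]$, and in the last it is the chain $[7,2,2]$.
\end{lemma}

\begin{proof}
Let $\sigma$ be given by Theorem \ref{th:greene}. By (\ref{eq:roots}), $Q$ has no vector of norm $1$, so no entry of $\sigma$ is zero. Thus $\sigma_0 = 1$. Lemma \ref{lem:degeneracy} gives
$$\sum \sigma_i (\sigma_i - 2) = 4g - p \geq 1,$$
so the largest entry of $\sigma$ is at least $3$. As $p \leq 19$, it is at most $4$.

If it is $4$, the other entries have sum at least $3$ and their squares have sum at most $3$. Hence $\sigma = (1,1,1,4)$ and $(p,g) = (19,6)$.

If it is $3$, the entries less than $3$ have sum at least $2$, so only one entry equals $3$. The displayed inequality then allows at most two entries equal to $1$. The possibilities for $\sigma$ are therefore
$$(1,1,3), \quad (1,2,3), \quad (1,1,2,3), \quad (1,2,2,3), \quad (1,1,2,2,3),$$
with $(p,g) = (11,3), (14,4), (15,4), (18,5), (19,5)$ respectively. The first and third have $g \leq 4$ and $p = 4g-1$, contrary to Lemma \ref{lem:orientable}.

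When $\sigma = (1,2,3)$, $P$ has two vertices and determinant $14$, so its weights are $3$ and $5$. When $\sigma = (1,1,1,4)$, $P$ is a chain with three vertices. The orthogonal complement of $\sigma$ contains two vectors of norm $2$ with inner product $-1$, so by (\ref{eq:roots}) there are two adjacent vertices of weight $2$. As the determinant is $19$, the third weight is $7$.
\end{proof}

\begin{proposition} \label{prop:positive}
If $K$ is hyperbolic, $p$ is a positive integer and $K(p)$ bounds a spherical plumbing, then $p \geq 18$.
\end{proposition}

\begin{proof}
Otherwise Lemma \ref{lem:list} shows that $(p,g) = (14,4)$ and that $K(14)$ bounds the chain $[3,5] = 14/5$. Then $-K(14)$ bounds the chain
$$14/9 = [2,3,2,2,2].$$
Deleting the vertex $v$ of weight $3$ leaves chains of determinants $2$ and $4$, so $\delta_v = 8/14$. Corollary \ref{cor:three} gives $n = 15$. But $n \leq 4g-2 = 14$ by (\ref{eq:EP}), a contradiction.
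\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lens}]
The slope is an integer $p$ by \cite{CGLS}, and we may assume that $p>0$. The lens space $K(p)$ has order $p$, and it is not $S^3$ by \cite{GL}. A lens space bounds a spherical plumbing whichever orientation it carries, so Proposition \ref{prop:positive} applies.
\end{proof}

\begin{remark}
{\rm The case $(14,4)$ can be excluded in a second way. Lemmas \ref{lem:degeneracy} and \ref{lem:orientable} force $n = 13$, so $\varphi$ has a single interior singularity, contrary to Theorem \ref{th:fixed}. This argument does not dispose of the case $(p,g) = (13,4)$ below, where it leaves open the possibility that $n = 12$.}
\end{remark}

\section{Proof of Theorem \ref{th:finite}} \label{finite}

Suppose that $0 < r < 17$ is a finite slope of the hyperbolic knot $K$. If $r$ is not an integer, it is a half-integer \cite{BZ}. Li and Ni \cite{LN} have listed the half-integral finite slopes which a hyperbolic knot might have, together with the knot Floer homology in each case. For the slopes less than $17$ in their list, $g \leq 2$ and $r \geq 17/2$ when $g = 2$. This is impossible, since $g \geq 2$ by (L2) and $r \leq 4g-1$ by Lemma \ref{lem:degeneracy}.

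So $r$ is an integer $p \leq 16$. By Proposition \ref{prop:positive}, $K(p)$ does not bound a spherical plumbing. Therefore $Y = -K(p)$ bounds a spherical plumbing $P$ with three legs.

Let $i \in \{g-1, g-2\}$. By (L1), $0 \leq i \leq p/2$. Since correction terms change sign with the orientation, (L3) and (\ref{eq:sharp}) provide a characteristic covector $x$, representing the $\hbox{Spin}^c$ structure labelled $i$, such that
\begin{equation} \label{eq:main}
(p - 2i)^2 = p \, \big( 9 - k + Q^{-1}(x,x) \big).
\end{equation}
We divide the rest of the proof according to the type of $Y$. The numerical parts of the argument recover small portions of the tables in \cite{Do, Gu, NZ}. We include them to keep the proof self-contained.

\subsection{$Y$ is tetrahedral, octahedral or icosahedral}

Here $(\alpha_1, \alpha_2, \alpha_3)$ is $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. If $b \geq 3$, then (\ref{eq:order}) gives $p \geq 21$. So $b = 2$, and in the three cases $p$ equals
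$$27 - 6q_2 - 6q_3, \qquad 36 - 8q_2 - 6q_3, \qquad 45 - 10q_2 - 6q_3 .$$
The ten plumbings with $p \leq 16$ are listed below. Taking $i = g-1$ in (\ref{eq:main}) gives $p - 2g + 2 \geq \sqrt{p(9-k)}$, and the last column records the resulting bound on $g$.

\begin{center}
\begin{tabular}{r|l|c|c}
$p$ & legs & $k$ & $g \leq$ \\ \hline
$1$ & $[2], [2,2], [2,2,2,2]$ & $8$ & $1$ \\
$2$ & $[2], [2,2], [2,2,2]$ & $7$ & $1$ \\
$3$ & $[2], [2,2], [2,2]$ & $6$ & $1$ \\
$7$ & $[2], [2,2], [2,3]$ & $6$ & $2$ \\
$9$ & $[2], [3], [2,2]$ & $5$ & $2$ \\
$10$ & $[2], [3], [2,2,2]$ & $6$ & $3$ \\
$11$ & $[2], [3], [2,2,2,2]$ & $7$ & $4$ \\
$13$ & $[2], [2,2], [3,2]$ & $6$ & $4$ \\
$14$ & $[2], [2,2], [4]$ & $5$ & $4$ \\
$15$ & $[2], [3], [3]$ & $4$ & $4$
\end{tabular}
\end{center}

In each row $g \leq 4$, so $p \leq 4g-2$ by Lemma \ref{lem:orientable}. As $g \geq 2$, the only remaining values of $(p,g)$ are
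$$(10,3), \quad (11,4), \quad (13,4), \quad (14,4).$$
In each of these cases $P$ has a unique vertex $v$ whose weight is not $2$, and
$$\delta_v = 6/10, \quad 7/11, \quad 10/13, \quad 5/14$$
respectively.

Suppose that $p$ is $11$ or $14$. Then $\delta_v$ has order $p$ in $\mathbb Q/\zz$, so $v^*$ generates the cokernel of $Q$, and $Q^{-1}(x,x) \equiv j^2 \delta_v \pmod 1$ for some integer $j$. With $i = 3$, equation (\ref{eq:main}) gives $Q^{-1}(x,x) = 3/11$ or $8/14$ respectively. In the first case $j^2 \equiv 2 \pmod{11}$, and in the second $j^2 \equiv 3 \pmod 7$. Neither congruence has a solution.

Suppose that $p$ is $10$ or $13$. Then Corollary \ref{cor:three} applies, and $n = p+1$. This is $11$ when $g = 3$ and $14$ when $g = 4$. Both values contradict the bound $n \leq 4g-3$ of Lemma \ref{lem:orientable}.

\subsection{$Y$ is a prism manifold}

Now two of the legs are single vertices $u, u'$ of weight $2$. The central vertex and the third leg form a chain $(b, a_1, \ldots, a_l)$, and $p = 4m$, where $m \leq 4$ is the determinant of the chain $(b-1, a_1, \ldots, a_l)$. Lemma \ref{lem:degeneracy} gives $g \geq m+1$.

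Delete the initial run of weights equal to $2$ from $(b, a_1, \ldots, a_l)$, and call what remains the {\it tail} $(c_1, \ldots, c_h)$. If $h = 0$ then $m = 1$. Otherwise $c_1 \geq 3$, and successive blow-downs show that $m$ is the determinant of $(c_1 - 1, c_2, \ldots, c_h)$. A chain of $h$ weights, each at least $2$, has determinant at least $h+1$, with equality only if all the weights are $2$. Hence
\begin{equation} \label{eq:tail}
h \leq m-1, \hbox{ and if } h = m-1 > 0 \hbox{ then the tail is } (3,2,\ldots,2).
\end{equation}

The $j = k-h \geq 2$ vertices outside the tail span a root lattice $D_j \subset \zz^j$, in which we may take $u = e_1 - e_2$ and $u' = e_1 + e_2$. A characteristic covector $x$ takes even values on $D_j$. Its restriction to $D_j$ is thus given by a vector $2y$, where the coordinates of $y \in \mathbb R^j$ are all integers or all half-integers. The second alternative holds exactly when
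$$\epsilon(x) = \tfrac12 \big( x(u') - x(u) \big) = 2y_2$$
is odd. In that case $Q^{-1}(x,x) \geq |2y|^2 \geq j$, because orthogonal projection to the span of $D_j$ does not increase norms.

The vector $u' - u$ pairs evenly with all of $\zz^k$ under $Q$, so the parity of $\epsilon(x)$ depends only on the $\hbox{Spin}^c$ structure which $x$ represents. It defines a non-constant affine map $\hbox{Spin}^c(Y) \to \zz/2$. Since $H^2(Y)$ is cyclic, this map takes different values on the structures labelled $g-1$ and $g-2$. Choose $i \in \{g-1, g-2\}$ for which $\epsilon$ is odd. Then (\ref{eq:main}) and (\ref{eq:tail}) give
$$(2m+2)^2 \geq (p - 2g + 4)^2 \geq (p-2i)^2 \geq 4m(9-h) \geq 4m(10-m).$$
This fails for $m = 1, 2, 3$. For $m = 4$ it forces $g = 5$ and $h = 3$, so the tail is $(3,2,2)$.

Thus $P$ has one vertex $v$ of weight $3$, and all its other weights are $2$. Deleting $v$ leaves $D_j \oplus A_2$, so $\delta_v = 12/16$. By Corollary \ref{cor:three}, $n = 17 = 4g-3$. By (\ref{eq:EP}), $\varphi$ has exactly one interior singularity, which it must fix. This contradicts Theorem \ref{th:fixed} and completes the proof of Theorem \ref{th:finite}. \qed

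\section{The Goda--Teragaito conjecture} \label{GT}

We need the Euler class of $\xi_{K,p}$.

\begin{lemma} \label{lem:euler}
The Euler class of $\xi_{K,p}$ is Poincar\'e dual to $\pm 2g\,\mu$ or to $\pm(2g-2)\mu$ in $H_1(K(p)) \cong \zz/p$.
\end{lemma}

\begin{proof}
Over $X$, both $\xi_{K,p}$ and the tangent planes to the fibres are transverse to the Reeb field, so they are isomorphic plane bundles. Near $K^*$ we may take the contact form to be rotationally symmetric. The radial vector field is then a section of $\xi_{K,p}$ which vanishes transversely along $K^*$, is tangent to the pages, and is transverse to $\partial X$. Extend it generically over $X$. By the Poincar\'e--Hopf theorem its zero set in $X$ has intersection number $\pm(2g-1)$ with $F$, and so is homologous to $\pm(2g-1)\mu$. Finally, $K^*$ is homologous to $\pm\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:GT}]
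The upper bound is contained in Lemma \ref{lem:degeneracy}. For $p \geq 20$, Greene's inequality
$$2g - 1 \leq p - 2\sqrt{(4p+1)/5}$$
\cite[Theorem 1.4]{Gr2} gives $p - 2g > 7$. For $p \leq 19$, Lemma \ref{lem:list} and Theorem \ref{th:lens} leave the pairs $(18,5)$, $(19,5)$ and $(19,6)$. The first two satisfy $2g + 8 \leq p$.

Suppose that $(p,g) = (19,6)$. Then $K(19)$ bounds the chain $[7,2,2] = 19/3$, so $-K(19)$ bounds the chain
$$19/16 = [2,2,2,2,2,4].$$
The vertex $v$ of weight $4$ has $\delta_v = 6/19$. The structure $\xi_{K,19}$ is tight by Theorem \ref{th:unwrap}, and its Euler class is non-zero by Lemma \ref{lem:euler}. It is therefore universally tight by Lemma \ref{lem:universal}(2), and Theorem \ref{th:unwrap} gives $n = 20$. By (\ref{eq:EP}), the interior singularities of $\varphi$ are either one $4$-pronged point or two $3$-pronged points. Theorem \ref{th:fixed} excludes the former, and shows that in the latter case $\varphi$ interchanges the two points.
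\end{proof}

{\small
\begin{thebibliography}{BBCW}

\bibitem[Ba]{Ba} K. L. Baker, {\it Small genus knots in lens spaces have small bridge number}, Algebr. Geom. Topol. {\bf 6} (2006).

\bibitem[BEV]{BEV} K. L. Baker, J. B. Etnyre and J. Van Horn-Morris, {\it Cabling, contact structures and mapping class monoids}, J. Differential Geom. {\bf 90} (2012).

\bibitem[BHS]{BHS} J. A. Baldwin, Y. Hu and S. Sivek, {\it Khovanov homology and the cinquefoil}, arXiv:2105.12102.

\bibitem[BH]{BH} S. Bleiler and C. Hodgson, {\it Spherical space forms and Dehn filling}, Topology {\bf 35} (1996).

\bibitem[BL]{BL} S. Bleiler and R. Litherland, {\it Lens spaces and Dehn surgery}, Proc. Amer. Math. Soc. {\bf 107} (1989).

\bibitem[BBCW]{BBCW} M. Boileau, S. Boyer, R. Cebanu and G. S. Walsh, {\it Knot commensurability and the Berge conjecture}, Geom. Topol. {\bf 16} (2012).

\bibitem[BZ]{BZ} S. Boyer and X. Zhang, {\it Finite Dehn surgery on knots}, J. Amer. Math. Soc. {\bf 9} (1996).

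\bibitem[Br]{Br} E. Brieskorn, {\it Rationale Singularit\"aten komplexer Fl\"achen}, Invent. Math. {\bf 4} (1968).

\bibitem[CGLS]{CGLS} M. Culler, C. McA. Gordon, J. Luecke and P. Shalen, {\it Dehn surgery on knots}, Ann. of Math. {\bf 125} (1987).

\bibitem[Do]{Do} M. Doig, {\it Finite knot surgeries and Heegaard Floer homology}, Algebr. Geom. Topol. {\bf 15} (2015).

\bibitem[FS]{FS} R. Fintushel and R. Stern, {\it Constructing lens spaces by surgery on knots}, Math. Z. {\bf 175} (1980).

\bibitem[Ga]{Ga} D. Gabai, {\it Problems in foliations and laminations}, in Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem[GO]{GO} D. Gabai and U. Oertel, {\it Essential laminations in $3$-manifolds}, Ann. of Math. {\bf 130} (1989).

\bibitem[Gh1]{Gh1} P. Ghiggini, {\it Knot Floer homology detects genus-one fibred knots}, Amer. J. Math. {\bf 130} (2008).

\bibitem[Gh2]{Gh2} P. Ghiggini, {\it On tight contact structures with negative maximal twisting number on small Seifert manifolds}, Algebr. Geom. Topol. {\bf 8} (2008).

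\bibitem[GS]{GS} P. Ghiggini and G. Spano, {\it Knot Floer homology of fibred knots and Floer homology of surface diffeomorphisms}, arXiv:2201.12411.

\bibitem[Gi]{Gi} E. Giroux, {\it Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. {\bf 141} (2000).

\bibitem[GT]{GT} H. Goda and M. Teragaito, {\it Dehn surgeries on knots which yield lens spaces and genera of knots}, Math. Proc. Cambridge Philos. Soc. {\bf 129} (2000).

\bibitem[GAW]{GAW} F. Gonz\'alez-Acu\~na and W. Whitten, {\it Imbeddings of three-manifold groups}, Mem. Amer. Math. Soc. {\bf 99} (1992).

\bibitem[GL]{GL} C. McA. Gordon and J. Luecke, {\it Knots are determined by their complements}, J. Amer. Math. Soc. {\bf 2} (1989).

\bibitem[Gr1]{Gr1} J. E. Greene, {\it L-space surgeries, genus bounds, and the cabling conjecture}, J. Differential Geom. {\bf 100} (2015).

\bibitem[Gr2]{Gr2} J. E. Greene, {\it The lens space realization problem}, Ann. of Math. {\bf 177} (2013).

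\bibitem[Gu]{Gu} L. Gu, {\it Integral finite surgeries on knots in $S^3$}, arXiv:1401.6708.

\bibitem[He]{He} M. Hedden, {\it Notions of positivity and the Ozsv\'ath--Szab\'o concordance invariant}, J. Knot Theory Ramifications {\bf 19} (2010).

\bibitem[HP]{HP} M. Hedden and O. Plamenevskaya, {\it Dehn surgery, rational open books and knot Floer homology}, Algebr. Geom. Topol. {\bf 13} (2013).

\bibitem[HW]{HW} M. Hedden and L. Watson, {\it On the geography and botany of knot Floer homology}, Selecta Math. {\bf 24} (2018).

\bibitem[Ho]{Ho} K. Honda, {\it On the classification of tight contact structures I}, Geom. Topol. {\bf 4} (2000).

\bibitem[HKM]{HKM} K. Honda, W. Kazez and G. Mati\'c, {\it Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. {\bf 169} (2007).

\bibitem[KMOS]{KMOS} P. Kronheimer, T. Mrowka, P. Ozsv\'ath and Z. Szab\'o, {\it Monopoles and lens space surgeries}, Ann. of Math. {\bf 165} (2007).

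\bibitem[LN]{LN} E. Li and Y. Ni, {\it Half-integral finite surgeries on knots in $S^3$}, Ann. Fac. Sci. Toulouse Math. {\bf 24} (2015).

\bibitem[Mo]{Mo} L. Moser, {\it Elementary surgery along a torus knot}, Pacific J. Math. {\bf 38} (1971).

\bibitem[Ni1]{Ni1} Y. Ni, {\it Knot Floer homology detects fibred knots}, Invent. Math. {\bf 170} (2007).

\bibitem[Ni2]{Ni2} Y. Ni, {\it A note on knot Floer homology and fixed points of monodromy}, Peking Math. J. {\bf 6} (2023).

\bibitem[Ni3]{Ni3} Y. Ni, {\it Exceptional surgeries on hyperbolic fibered knots}, arXiv:2007.11774.

\bibitem[NZ]{NZ} Y. Ni and X. Zhang, {\it Finite Dehn surgeries on knots in $S^3$}, Algebr. Geom. Topol. {\bf 18} (2018).

\bibitem[OS1]{OS1} P. Ozsv\'ath and Z. Szab\'o, {\it On the Floer homology of plumbed three-manifolds}, Geom. Topol. {\bf 7} (2003).

\bibitem[OS2]{OS2} P. Ozsv\'ath and Z. Szab\'o, {\it On knot Floer homology and lens space surgeries}, Topology {\bf 44} (2005).

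\bibitem[OS3]{OS3} P. Ozsv\'ath and Z. Szab\'o, {\it Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. {\bf 11} (2011).

\bibitem[OS4]{OS4} P. Ozsv\'ath and Z. Szab\'o, {\it Heegaard Floer homology and contact structures}, Duke Math. J. {\bf 129} (2005).

\bibitem[Ras]{Ras} J. Rasmussen, {\it Lens space surgeries and L-space homology spheres}, arXiv:0710.2531.

\bibitem[RR]{RR} J. Rasmussen and S. D. Rasmussen, {\it Floer simple manifolds and L-space intervals}, Adv. Math. {\bf 322} (2017).

\bibitem[Th]{Th} W. P. Thurston, {\it On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. {\bf 19} (1988).

\bibitem[Wa]{Wa} S. Wang, {\it Cyclic surgery on knots}, Proc. Amer. Math. Soc. {\bf 107} (1989).

\bibitem[Wu1]{Wu1} Y.-Q. Wu, {\it Cyclic surgery and satellite knots}, Topology Appl. {\bf 36} (1990).

\bibitem[Wu2]{Wu2} H. Wu, {\it Legendrian vertical circles in small Seifert spaces}, Commun. Contemp. Math. {\bf 8} (2006).

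\end{thebibliography}
}

\end{document}
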